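\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\vol}{vol}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem*{thmA}{\bf Theorem A}
\newtheorem*{thmB}{\bf Theorem B}
\newtheorem*{thmC}{\bf Theorem C}
\newtheorem*{thmD}{\bf Theorem D}
\newtheorem*{dfn*}{\bf Definition}

\title[Stability without coercivity]{Stability without coercivity for toric polarizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

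\begin{abstract}
The K-energy of a toric polarized manifold is coercive modulo the torus exactly when the moment polytope is uniformly K-stable. Donaldson's conjecture for toric manifolds says that uniformity can be dropped, and he proved it for surfaces. We disprove it in every dimension $n\geq3$. Testing piecewise-linear functions with real coefficients does not repair the conjecture, for K\"ahler classes when $n\geq3$ and for polarizations when $n\geq4$. The version for extremal metrics already fails for toric surfaces. We also prove that K-polystability of a toric manifold can be checked on toric test configurations.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

This paper concerns the Yau--Tian--Donaldson conjecture for a toric polarized manifold $(X,L)$ of dimension $n$, with torus $T$ and moment polytope $P$. Donaldson \cite{Don02} expressed the stability of $(X,L)$ through the functional
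\[
L_P(f)=\int_{\partial P}f\,d\sigma-\hat S\int_Pf,\qquad \hat S=\frac{\sigma(\partial P)}{\vol(P)}.
\]

\begin{dfn*}
The polytope $P$ is \emph{K-polystable} if $L_P(f)\geq0$ for all convex rational piecewise-linear $f$, with equality only for affine $f$. It is \emph{uniformly K-stable} if there is $\e>0$ such that all these $f$ satisfy
\[
L_P(f)\geq\e\|f\|_J,\qquad
\|f\|_J=\inf_{\ell\text{ affine}}\Big\{\frac1{\vol(P)}\int_P(f+\ell)-\min_P(f+\ell)\Big\}.
\]
\end{dfn*}

Hisamoto \cite{His16} computed the slope of the reduced $J$-functional and proved that the K-energy is $T$-coercive if and only if $P$ is uniformly K-stable. By Chen--Cheng \cite{CC21}, coercivity yields a constant scalar curvature K\"ahler (cscK) metric. Boucksom--Jonsson \cite{BJ25} extended the slope formula to reductive groups and finite energy rays. Trusiani \cite{Tru26}, building on Li \cite{Li22}, extended the uniform correspondence to all polarized manifolds.

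The remaining question in the toric theorem is whether uniformity is needed. Donaldson conjectured that K-polystability suffices, and proved this for $n\leq2$ \cite{Don02,Don09}. Outside the toric class, Liu \cite{Liu26} has given a counterexample of dimension five, a projective bundle over four curves of high genus. A stronger condition has been expected to be necessary for polytopes too (see \cite{LSY26}), but to our knowledge no example was known. We settle the question in all remaining dimensions.

\begin{thmA}
For every $n\geq3$ there is a toric polarized manifold $(X,L)$ of dimension $n$ which is K-polystable with respect to all normal test configurations, equivariant or not, but is not uniformly K-stable. Its K-energy is not $T$-coercive, and $c_1(L)$ contains no cscK metric.
\end{thmA}

Here $L_P$ vanishes on a function with an irrational crease. This mechanism is due to Apostolov--Calderbank--Gauduchon--T\o nnesen-Friedman \cite{ACGT08}, and it also underlies \cite{Liu26}. It suggests repairing the conjecture by allowing real coefficients, and Tian--Zhang \cite{TZ26} propose to admit test configurations with irrational polarization. Our second theorem shows that this is not enough.

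\begin{thmB}
For every $n\geq3$ there are a Delzant polytope $P\subset\R^n$ and a convex function $g$ on $P$, which is not piecewise-linear, with the following property. We have $L_P(f)\geq0$ for all convex $f$, with equality exactly when $f=cg+\ell$ with $c\geq0$ and $\ell$ affine. Thus $L_P$ is positive on every non-affine convex piecewise-linear function with real coefficients, but the K\"ahler class contains no cscK metric.

For $n\geq4$ one can take $P$ to be a lattice polytope. Then $(X,L)$ is K-polystable even with respect to all normal test configurations with real polarization.
\end{thmB}

Tian--Zhang \cite{TZ26} found a K-semistable toric surface on which $L_P$ vanishes on a smooth non-affine function. By Donaldson's theorem that surface is not K-polystable.

For extremal metrics one replaces $\hat S$ by the extremal affine function, and obtains \emph{relative} K-polystability \cite{Sze07}. The analogue of Donaldson's theorem for surfaces then fails.

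\begin{thmC}
For every $n\geq2$ there is a relatively K-polystable toric polarized manifold $(X,L)$ of dimension $n$ such that $c_1(L)$ contains no extremal metric.
\end{thmC}

To pass from polytopes to arbitrary test configurations we prove the following. It is the case of a toric manifold and its torus in a conjecture stated by Codogni--Stoppa \cite{CS16}. The corresponding statement for semistability holds in general \cite{TZ26}.

\begin{thmD}
A toric polarized manifold is K-polystable with respect to all normal test configurations if and only if its polytope is K-polystable.
\end{thmD}

Section 1 reduces the study of certain polytopes to signed measures in dimension one or two, and proves an arithmetic lemma which makes our examples rational. Section 2 proves Theorem D, Section 3 proves Theorems A and C, and Section 4 proves Theorem B. The last section says what is left open.

\section{Preliminary materials}

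Polytopes lie in $M_\R=\R^n$, where $M=\Z^n$ has dual lattice $N$. A Delzant polytope has rational normals but may have irrational vertices. One with rational vertices becomes a lattice polytope after a dilation, which affects none of our conditions. Convex functions are assumed continuous.

\subsection{Null functions}
On a facet $\{\ell=0\}$ with $d\ell$ primitive, $\sigma$ is defined by $d\sigma\wedge d\ell=\pm dx$. For an affine function $A$ put
\[
L_A(f)=\int_{\partial P}f\,d\sigma-\int_PAf.
\]
We call a functional or signed measure \emph{semistable} if it is nonnegative on convex functions. The convex functions on which it vanishes are its \emph{null functions}. A semistable $L_A$ kills affine functions, so $A$ is then the extremal affine function. In particular $A=\hat S$ if $A$ is constant.

\begin{lem}\label{null}
If $L_A$ is semistable and has a non-affine null function, then the K\"ahler class contains no extremal metric. If moreover $A$ is constant and $P$ is a lattice polytope, then $P$ is not uniformly K-stable and the K-energy is not $T$-coercive.
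\end{lem}

\begin{proof}
An extremal metric may be assumed torus-invariant \cite{Cal85}. By \cite{CLS14} it gives $\e>0$ such that $L_A(f)\geq\e\int_{\partial P}f\,d\sigma$ for all convex $f\geq0$ vanishing at a fixed interior point. This excludes non-affine null functions. For the second assertion, approximate the null function uniformly by convex rational piecewise-linear functions and apply \cite[Theorem D]{His16}.
\end{proof}

\subsection{Polytopes fibred in boxes}
Let $B$ be a Delzant polytope, and let $w_1,\dots,w_d$ be positive concave piecewise-linear functions on $B$ with rational slopes. Suppose that
\[
P=\{(p,z):p\in B,\ |z_i|\leq w_i(p)\text{ for all }i\}
\]
is Delzant. On a domain of linearity of $w_i$, let $1/\beta_i$ be the least common denominator of the components of $\nabla w_i$. The two facets over this domain carry the measure $\beta_i\,dp\prod_{j\neq i}dz_j$. Put $\kappa_i=\beta_i/w_i$. For an affine function $A$ on $B$ define
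\[
\mu=w_1\cdots w_d\Big(\big(\textstyle\sum_i\kappa_i-A\big)\,dp+d\sigma_B\Big).
\]
The next lemma uses the decomposition into cones, as in Zhou--Zhu \cite{ZZ08}.

\begin{lem}\label{box}
Suppose that $\mu$ is semistable and that, almost everywhere,
\begin{equation}\label{fibre}
\textstyle\sum_i\kappa_i+\min_i\kappa_i>A.
\end{equation}
Then $L_A$ is semistable. Its null functions are the sums of a null function of $\mu$ and a linear function of $z$.
\end{lem}

\begin{proof}
Let $f$ be convex. On the box over $p$, let $\bar f$ be its average, $f_i$ its average over the two faces $|z_i|=w_i$, and $f_0=f(p,0)$. Then $f_0\leq\bar f\leq f_i$. Dividing the box into $2d$ pyramids with apex $0$ gives $(d+1)\bar f\leq f_0+\sum_{i\geq1}f_i$. Hence
\[
\textstyle\sum\kappa_if_i-A\bar f\ \geq\ \big(\sum\kappa_i+\min\kappa_i-A\big)(\bar f-f_0)+\big(\sum\kappa_i-A\big)f_0 .
\]
Multiply by $w_1\cdots w_d$, integrate, and use $\bar f\geq f_0$ over $\partial B$. We get $2^{-d}L_A(f)\geq\mu(f_0)$.

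Equality forces $\bar f=f_0$, so $f$ is affine on each box. The Hessian of $f$ is then a semipositive matrix of measures with zero $zz$-block, so its mixed block vanishes too. Thus $f-f_0$ is a linear function of $z$. The converse is clear.
\end{proof}

Adding a small rational constant $w_{d+1}$ and replacing $A$ by $A+1/w_{d+1}$ preserves \eqref{fibre} and multiplies $\mu$ by a constant. So it suffices to construct each example in its lowest dimension. We use two cases, in both of which $w_1=w$, $\beta_1=\beta$ and
\begin{equation}\label{mu}
\mu=(\beta v-Rw)\,dp+vw\,d\sigma_B.
\end{equation}
\begin{itemize}
\item[(I)] $d=1$, $v=1$ and $R=A$.
\item[(II)] $d=2$, $w_2=v$ is affine with integral slope, and $R=Av-1$.
\end{itemize}
In case (II), $P$ is Delzant as soon as $\{|z_1|\leq w\}$ is.

\subsection{An arithmetic lemma}
The following rests on Liouville's identity from Waring's problem.

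\begin{lem}\label{arith}
Let $\varphi_1,\dots,\varphi_l\colon\R\to\R^q$ be polynomial maps over $\Q$ of degree at most $5$, with $\varphi_i(0)=0$, whose images together span $\R^q$. For every $\delta>0$ there is a nonempty open set $U_\delta\subset\R^q$ each of whose rational points has the form
\[
\sum_i\sum_{e\in\cE_i}\varphi_i(e),\qquad \cE_i\subset\Q\cap(\delta,2\delta),\quad\#\cE_i=384.
\]
In particular $U_\delta$ shrinks to the origin as $\delta\to0$.
\end{lem}

\begin{proof}
Let $x\in\Q^4$ and $\nu=|x|^2$. The sum of a polynomial $\varphi$ of degree at most $5$ over the $24$ numbers $\tau\pm x_i\pm x_j$ $(i<j)$ is
\[
24\varphi(\tau)+6\nu\varphi''(\tau)+\tfrac12\nu^2\varphi^{(4)}(\tau).
\]
By Lagrange's theorem every positive rational $\nu$ occurs, and the rational $x$ are then dense on the sphere. Given positive rationals $\nu,Q$ with $Q<\nu^2$, write $Q=b_1^2+\dots+b_4^2$ and use the eight values $\nu\pm b_i$. We obtain $192$ numbers over which $\varphi$ sums to
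\[
192\varphi(\tau)+48\nu\varphi''(\tau)+(4\nu^2+Q)\varphi^{(4)}(\tau).
\]
Take two such systems $(\tau_j,\nu_j,Q_j)$, with $\tau_1\neq\tau_2$ in $(\delta,2\delta)$, $\tau_2\in\Q$ fixed, and $\nu_j$ small. By density the $384$ numbers can be chosen distinct.

Their first power sum determines $\tau_1$. The next two then determine $\nu_1,\nu_2$, and the last two $Q_1,Q_2$, through invertible linear systems. The inverse map is thus rational over $\Q$. Hence all rational points of a nonempty open set $\Omega\subset\R^5$ occur as the first five power sums. The sum in the statement is a surjective rational linear function of the power sums of the $\cE_i$. Let $U_\delta$ be the image of $\Omega^l$. Rational points are dense in the fibre over a rational point, which proves the lemma.
\end{proof}

\section{Test configurations without symmetry}

Let $P$ be a lattice Delzant polytope of volume $V$, and let $(\cX,\cL)$ be a normal test configuration with $\cL$ a relatively ample $\Q$-line bundle. Below, $k$ runs over the multiples of a sufficiently divisible $k_0$. Put $\cR_k=H^0(X,kL)$ and $N_k=\dim\cR_k$.

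The test configuration defines a multiplicative, linearly bounded $\Z$-filtration $\cF$ of $\cR=\bigoplus\cR_k$. Its graded ring $\cR^0$ is the section ring of $(\cX_0,\cL_0)$. The Donaldson--Futaki invariant is defined by the expansion
\[
\frac{\text{sum of the jumping numbers on }\cR_k}{kN_k}=F_0-\frac{\DF}{2k}+O(k^{-2});
\]
see \cite{BHJ17}. K-polystability means that $\DF\geq0$, with equality only for products. As in \cite{WN12,Sze15,CS16}, we replace $\cF$ by a torus-invariant filtration.

\subsection{The convex transform}
Order $M$ lexicographically. For a nonzero $s\in\cR_k$ let $\nu(s)\in kP\cap M$ be the least exponent occurring in $s$. Put
\[
\lambda_k(m)=\max\{\lambda:\ \nu(s)=m\text{ for some }s\in\cF^\lambda\cR_k\}.
\]
These integers are the jumping numbers of $\cR_k$, and they are superadditive in $(k,m)$.

Let $f$ be the largest lower semicontinuous convex function on $P$ such that
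\[
\delta_k(m):=-kf(m/k)-\lambda_k(m)\geq0\quad\text{for all }k,m.
\]
It is bounded, hence continuous, because $P$ is a polytope. The function $-f$ is the concave transform of $\cF$, so $F_0=-V^{-1}\int_Pf$ by \cite{BC11,WN12}.

\begin{lem}\label{DF}
We have
\begin{gather*}
V\DF(\cX,\cL)\geq L_P(f)+2\limsup_k k^{-n}\sum_m\delta_k(m),\\
\liminf_k k^{-n}\sum_m\delta_k(m)\geq\tfrac16\vol\{\nabla f\notin N\}.
\end{gather*}
\end{lem}

\begin{proof}
We first prove the inequality
\begin{equation}\label{EM}
\sum_{m\in kP\cap M}f(m/k)\geq k^n\int_Pf+\frac{k^{n-1}}2\int_{\partial P}f\,d\sigma-o(k^{n-1}),
\end{equation}
for which see also \cite{LSY26}. Take a smooth partition of unity $(\chi_p)$ indexed by the vertices, where the support of $\chi_p$ misses the facets not containing $p$. Near this support, $P$ is an orthant in lattice coordinates at $p$. There $f$ is at most its multilinear interpolant on the grid of mesh $1/k$. Integrate this inequality against $k^n\chi_p$. The coefficient of $f(m/k)$ is $\chi_p(m/k)+O(k^{-2})$ at interior points, and $\frac12\chi_p(m/k)+O(k^{-1})$ at points on exactly one facet. It is $O(1)$ at the other $O(k^{n-2})$ points. Summing over $p$ gives \eqref{EM}.

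Now use $\sum\delta_k=-k\sum f(m/k)-\sum\lambda_k$ and $N_k=Vk^n+\frac12\hat SVk^{n-1}+O(k^{n-2})$. This gives the first assertion.

For the second, let $f$ be differentiable at an interior point $x$ with $\nabla f(x)\notin N$. There is $e\in M$ such that $\partial_ef(x)$ has distance at least $1/3$ from $\Z$. For $m=\lfloor kx\rfloor$, the number $k\big(f((m+e)/k)-f(m/k)\big)$ tends to $\partial_ef(x)$. It is congruent to $\delta_k(m)-\delta_k(m+e)$ modulo $\Z$. So
\[
\liminf_k\big(\delta_k(m)+\delta_k(m+e)\big)\geq\tfrac13.
\]
Up to a set of small measure, $\{\nabla f\notin N\}$ is a finite union of disjoint compact sets, on each of which one $e$ works. Their translates by $e/k$ are disjoint for large $k$. Fatou's lemma finishes the proof.
\end{proof}

\subsection{Rigidity}
Let $\ell\leq f$ be an affine function, and put
\[
\Gamma_k=\{m\in kP\cap M:\lambda_k(m)=-k\ell(m/k)\},\qquad
\theta=\limsup_k\big(1-\#\Gamma_k/N_k\big).
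\]

\begin{prop}\label{rigid}
\begin{itemize}
\item[(i)] If $\theta<(\cL^n\cdot Z)/L^n$ for every reduced irreducible component $Z$ of $\cX_0$, then $\cX_0$ is integral.
\item[(ii)] If $\theta=0$, then $(\cX,\cL)$ is a product.
\end{itemize}
\end{prop}

\begin{proof}
Choose $s_{k,m}\in\cF^{\lambda_k(m)}\cR_k$ with $\nu(s_{k,m})=m$. Their classes form a basis of $\cR^0_k$. For a nonzero $a\in\cR^0_k$, let $\nu_0(a)$ be the least $m$ occurring in $a$, and put $\nu_0(0)=\infty$. Expanding $s_{k,m}s_{k',m'}$ in the basis shows that $\nu_0(ab)\geq\nu_0(a)+\nu_0(b)$. Equality holds if $\lambda$ is additive at the two indices $\nu_0(a),\nu_0(b)$.

Call $a$ \emph{good} if $\nu_0(a)\in\Gamma_k$. Since $\lambda_k(m)\leq-k\ell(m/k)$ and $\lambda$ is superadditive, a product of good elements is good, and $\nu_0$ is additive on good elements. Note also that $\nu_0$ takes exactly $\dim W$ finite values on a subspace $W\subset\cR_k^0$.

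(i) As $\cX$ is normal, $\cX_0$ has pure dimension $n$ and no embedded points. So the support of a nonzero homogeneous $a$ contains a component $Z$, and
\[
\dim a\cR^0_l\geq(\cL^n\cdot Z)\,l^n/n!-O(l^{n-1}).
\]
Hence $a$ has a good multiple. Products of good elements are nonzero, so $\cR^0$ is a domain.

(ii) By (i), multiplication by a nonzero homogeneous $a$ is injective. The functions $\nu_0(b)$ and $\nu_0(ab)$ define two complete flags in $\cR^0_l$. Take a basis adapted to both. For all but $o(l^n)$ of its members $b$, both $b$ and $ab$ are good. Fix such a $b$ and put
\[
\tilde\nu(a)=\nu_0(ab)-\nu_0(b).
\]
For any good $b'$ we have $\nu_0(ab)+\nu_0(b')=\nu_0(abb')\geq\nu_0(ab')+\nu_0(b)$. Therefore
\[
\tilde\nu(a)=\max_{b'\text{ good}}\big(\nu_0(ab')-\nu_0(b')\big),
\]
independently of $b$. Taking products, we see that $\tilde\nu$ is additive and that one $b$ serves for any finite set of elements $a$. By the last formula, $\tilde\nu$ is thus a valuation with one-dimensional leaves on each $\cR^0_k$. It takes exactly $N_k$ values there, and these include $\Gamma_k$.

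Suppose that $a\in\cR^0_k$ has $\tilde\nu(a)=kx$ with $x\notin P$. The values in degree $2jk$ include both $\Gamma_{2jk}$ and $jkx+\Gamma_{jk}$. The part of $\frac12(x+P)$ outside $P$ has positive volume. So for large $j$ there are more than $N_{2jk}$ values, which is absurd. Hence the set of values in degree $k$ is exactly $kP\cap M$.

The value semigroup is thus finitely generated, with algebra $\cR$. By \cite{And13}, a graded domain with such a valuation degenerates flatly to its semigroup algebra. So $(\cX_0,\cL_0)$ degenerates to $(X,L)$. In the Hilbert scheme of $\mathbb P^{N_{k_0}-1}$, each of $[X]$ and $[\cX_0]$ now lies in the closure of the orbit of the other. The two orbits therefore coincide.

Let $\rho$ be the one-parameter subgroup of $\mathrm{GL}(N_{k_0})$ which induces $\cX$. Let $\mathfrak q$ be a $\rho$-invariant complement to the Lie algebra of the stabilizer of $[\cX_0]$. The map $\zeta\mapsto e^\zeta[\cX_0]$ is an equivariant local isomorphism from $\mathfrak q$ to the orbit. Hence $\rho(\tau)[X]=e^{\zeta(\tau)}[\cX_0]$, where $\zeta(\tau)=\mathrm{Ad}\,\rho(\tau)\,\zeta(1)$ tends to $0$ with $\tau$. So $\zeta(1)$ has only positive weights and is nilpotent. Then $e^{\zeta(\tau)}$ is an equivariant algebraic trivialization of $(\cX,\cL)$.
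\end{proof}

\subsection{Proof of Theorem D}
Necessity follows from the toric test configurations of \cite{Don02}. Conversely, let $P$ be K-polystable. By approximation $L_P$ is semistable, so $\DF\geq0$ by Lemma \ref{DF}.

Suppose that $\DF=0$. Then $L_P(f)=0$, $\sum\delta_k=o(k^n)$, and $\nabla f\in N$ almost everywhere. So $f$ is locally piecewise-linear in the interior. On a piece where $f=\langle\xi,x\rangle+c$ we have $\delta_k\equiv-kc$ modulo $\Z$. Thus $kc\to0$ in $\R/\Z$, which forces $k_0c\in\Z$.

The values of these affine pieces at the vertices of $P$ are vectors with entries in $k_0^{-1}\Z$, bounded from above. By Dickson's lemma, finitely many of them dominate all the others. Hence $f$ is rational piecewise-linear, and therefore affine. The $\delta_k(m)$ are now integers, so all but $o(k^n)$ of them vanish. Apply Proposition \ref{rigid} (ii) with $\ell=f$. \qed

\subsection{Real polarizations}
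A \emph{real polarization} of $\cX$ is a relatively ample class $\cL+D$, where $D$ is an $\R$-Cartier divisor supported on $\cX_0$. The intersection formula for $\DF$ \cite{BHJ17} extends continuously to such classes.

\begin{prop}\label{real}
Suppose that $L_P$ is semistable, and that every null function which is locally piecewise-linear in the interior is affine. Then $\DF\geq0$ for every real polarization, with equality only if $\cX$ is a product.
\end{prop}

\begin{proof}
Nonnegativity follows by continuity. Suppose that $\DF=0$, and approximate $D$ by $\Q$-Cartier divisors $D_j$. If $-\e\cX_0\leq D_i-D_j\leq\e\cX_0$, the corresponding transforms satisfy $|f_i-f_j|\leq\e$. So $f_j$ converges uniformly to some $f$, and $\nabla f_j\to\nabla f$ almost everywhere.

By Lemma \ref{DF}, $L_P(f)=0$ and $\vol\{\nabla f_j\notin N\}\to0$. Hence $f$ has integral gradient almost everywhere, and so it is affine with some slope $\xi\in N$. It follows that $f_j$ equals its supporting function $\ell_j=\langle\xi,x\rangle+c_j$ on a convex set of volume $V-o(1)$.

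On this set $\delta_k\equiv-kc_j$ modulo $\Z$. If $k_0c_j\notin\Z$, then $\delta_k\geq1/2$ there for infinitely many $k$, which Lemma \ref{DF} forbids for large $j$. So $\delta_k$ is an integer on this set, and the number $\theta$ attached to $\ell_j$ tends to $0$. The degrees $(\cL+D_j)^n\cdot Z$ stay bounded away from zero. By Proposition \ref{rigid} (i), $\cX_0$ is integral. Then $D$ is a multiple of $\cX_0$ and does not affect $\DF$. Apply Theorem D.
\end{proof}

\section{Irrational creases}

Here $B$ is an interval with coordinate $t$. We prescribe $\mu=F''$ in the middle, where $F$ has irrational double zeros, and then close the polytope just beyond them. Slopes with denominators are used to lower the boundary measure, as in Donaldson's unstable example \cite{Don02}.

\subsection{Closing the polytope}

\begin{lem}\label{cap}
Let $v,R,w$ be affine functions over $\Q$, positive at a point $t_0$, and let $w$ have integral slope $s$. Let $F\in\Q[t]$ satisfy
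\[
F''=v-Rw,\qquad F(t_0)=F'(t_0)=0,\qquad 0<F''(t_0)<v(t_0)/2.
\]
There are a rational $t_+>t_0$, arbitrarily close to $t_0$, and a positive concave rational piecewise-linear function $\tilde w$ on $[t_0,t_+]$, with the following properties.
\begin{itemize}
\item[(i)] $\tilde w=w$ near $t_0$, and its successive slopes are $s,\ s-\frac12,\ s-1,\ s-2,\ s-3,\dots$.
\item[(ii)] The $C^1$ solution of $\tilde F''=\beta v-R\tilde w$ which equals $F$ near $t_0$ is positive on $(t_0,t_+)$. It satisfies $\tilde F(t_+)=0$ and $\tilde F'(t_+)=-v(t_+)\tilde w(t_+)$.
\end{itemize}
\end{lem}

\begin{proof}
Lower the slope of $w$ by $1/2$ at a rational $b>t_0$ close to $t_0$. Beyond $b$ we have $\beta=1/2$. So, on a fixed neighbourhood of $t_0$, the second derivative of the solution is at most a negative constant beyond $b$. The numbers $F(b)$ and $F'(b)$ are positive and tend to $0$ as $b\to t_0$. Hence the solution has a first zero beyond $b$, close to $t_0$, at which its derivative is small and negative.

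Lower the slope by another $1/2$ at a rational point $b'$ just before this zero. Call the resulting functions $w_0$ and $F_0$. The first zero $t_1>b'$ of $F_0$ satisfies
\[
-v(t_1)w_0(t_1)<F_0'(t_1)<0,
\]
and $F_0$ is a polynomial over $\Q$ beyond $b'$.

Fix a small $\e>0$, and then a rational $t_+>t_1$ very close to $t_1$. We seek
\[
\tilde w=w_0-\sum_{e\in\cE}(t-t_++e)_+,
\]
where $\cE\subset\Q\cap(0,\e)$ is finite. With $v$ and $R$ evaluated at $t_+$, the two conditions at $t_+$ read $\sum_{e\in\cE}\varphi(e)=(c_1,c_2)$, where
\begin{gather*}
\varphi(e)=\Big(\frac R6e^3-\frac{R'}{12}e^4,\ \ ve-\frac R2e^2+\frac{R'}6e^3\Big),\\
(c_1,c_2)=\big(-F_0(t_+),\ F_0'(t_+)+v\,w_0(t_+)\big)\in\Q^2.
\end{gather*}
As $t_+$ decreases to $t_1$, the number $c_1$ tends to $0$ from above and $c_2$ has a positive limit. So there is $e_0\in(0,\e)$ with $\varphi(e_0)=(c_1,c_2')$ and $c_2'<c_2$.

The first component of $\varphi(e)$ is negligible against the second as $e\to0$. Hence every point near $(c_1,c_2)$ is a limit of sums $\sum_{\cE'}\varphi$, where $\cE'$ consists of one rational number near $e_0$ and many very small ones. Apply Lemma \ref{arith} to $\varphi$ with $\delta$ much smaller than $e_0$. Choose $\cE'$ disjoint from $(\delta,2\delta)$ with $(c_1,c_2)-\sum_{\cE'}\varphi\in U_\delta$. This point is rational, so the lemma completes $\cE'$ to a solution $\cE$.

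The second equation bounds $\sum e$ independently of $\e$. So $\tilde F'=F_0'+O(\e)<0$ on $[t_+-\e,t_+]$, while $\tilde F=F_0$ to the left of this interval. Thus $\tilde F>0$ on $(t_0,t_+)$ and $\tilde w(t_+)>0$. By concavity $\tilde w$ is positive.
\end{proof}

\subsection{Proof of Theorems A and C}
Put $t_0=1/\sqrt7$ and $w=1-t$. For Theorem A we take case (II) with
\[
v=1+t,\qquad A=\tfrac{21}{10},\qquad F=\tfrac7{40}\big(t^2-\tfrac17\big)^2.
\]
For Theorem C we take case (I) with
\[
A=\tfrac{21}{20}(1+t),\qquad F=\tfrac7{80}\big(t^2-\tfrac17\big)^2.
\]
In both cases $F''=v-Rw$. The values of $F''(\pm t_0)$ are $\frac15$ and $\frac1{10}$ respectively, which are less than $v(\pm t_0)/2$. Apply Lemma \ref{cap} at $t_0$, and at $-t_0$ after reversing $t$. We obtain $\tilde w$ and $\tilde F$ on a rational interval $B=[t_-,t_+]$.

By (i), the polygon $\{|z_1|\leq\tilde w\}$ is Delzant. So we have a rational Delzant polytope $P$, of dimension three or two respectively.

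We check \eqref{fibre}, first in case (II). On $[-t_0,t_0]$ we have $\kappa_1+\kappa_2\geq2$ and $\min\kappa_i>0.7$. On the two short end intervals $\kappa_1\geq1/(2w)$. With this value of $\kappa_1$, the left side of \eqref{fibre} exceeds $2.25$ at both $t_0$ and $-t_0$. In case (I) the condition is $2\beta>A\tilde w$. It holds because $Aw\leq\frac{21}{20}$ in the middle and $Aw=\frac9{10}$ at $\pm t_0$.

By \eqref{mu} and (ii), $\mu$ is the second derivative of $\tilde F$ extended by zero. Thus $\mu(g)=\int\tilde F\,dg'$ for convex $g$. In the interior, $\tilde F$ is positive except at $\pm t_0$. By Lemma \ref{box}, $L_A$ is semistable and its null functions are
\[
\ell+a\,(t-t_0)_++b\,(-t-t_0)_+,\qquad a,b\geq0,\quad\ell\text{ affine}.
\]
Since $t_0$ is irrational, such a function is rational piecewise-linear only if it is affine. Lemma \ref{null} and Theorem D complete the proofs. \qed

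\section{Curved creases}

Now $B$ is a polygon with coordinates $(x,y)$, and all data are \emph{even}, that is, invariant under $y\mapsto-y$. The null function will be $\max\{|y|,\psi(x)\}$, with $\psi$ strictly convex on an interval. The measure $\mu$ will be positive except on a few thin regions where $\beta=1/2$.

\subsection{Two lemmas}

\begin{lem}\label{conc}
Given $\varrho,C>0$ there is $\e>0$ with the following property. Let $\nu=\nu_+-\nu_-$ be a signed measure on a compact convex set in $\R$ or $\R^2$ containing the ball $\mathbb B(b,2\varrho)$. Suppose that
\begin{itemize}
\item $\nu$ kills affine functions;
\item $\nu_+$ has mass at most $C$, and density at least $1$ on $\mathbb B(b,2\varrho)\setminus\mathbb B(b,\varrho)$;
\item $\nu_-$ is supported in $\mathbb B(b,\e)$.
\end{itemize}
Then $\nu$ is semistable, and its null functions are affine on the convex hull of the support of $\nu_+$.
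\end{lem}

\begin{proof}
Let $g$ be convex. We may assume $g\geq g(b)=0$. Then $g$ increases along rays from $b$, and the sub-mean inequality gives $\sup_{\mathbb B(b,\varrho)}g\leq C_\varrho\,\nu_+(g)$. By convexity, $\nu_-(g)\leq C(\e/\varrho)C_\varrho\,\nu_+(g)$. So $\nu(g)\geq\frac12\nu_+(g)$ for small $\e$.
\end{proof}

Call an even function $u$ on $\R^2$ \emph{admissible} if it is the maximum of finitely many affine functions with rational constants and integral slopes, not all collinear. Call it \emph{unimodular} if, moreover, exactly three pieces meet at each vertex of its corner locus, and their slopes form a triangle of area $1/2$.

\begin{lem}\label{refine}
An admissible $u$ is a uniform limit of unimodular functions. If $u=\max\{u^1,u^2\}$ with $u^1$ unimodular, these can be taken equal to $u$ on any given compact subset of $\{u^1>u^2\}$.
\end{lem}

\begin{proof}
The subdifferentials of $u$ subdivide the convex hull of its slopes. To \emph{raise} a lattice point $s$ of this polygon, take the supporting affine function $\ell$ of slope $s$. Replace $u$ by the maximum of $u$, $\ell+\e$ and the mirror image of $\ell+\e$, for a small rational $\e>0$. This refines the subdivision and makes $s$ a vertex.

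Raise successively the lattice points which are not vertices. All cells are then triangles of area $1/2$ or parallelograms of area $1$. No cell crosses the axis of symmetry, because it would be symmetric and contain a lattice point other than its vertices. So raising one vertex of each parallelogram finishes the construction.

Four pieces of $u^1$ never meet. Hence, in the second situation, we need only raise functions $\ell$ which are not pieces of $u^1$. Such an $\ell$ does not touch the graph over an open set where $u=u^1$. So a small $\e$ changes nothing on the compact set.
\end{proof}

Near any point, the slopes of a close approximation lie in the subdifferential of $u$ at that point. A bounded edge across which the slope jumps by $K$ times a primitive vector splits into $K$ parallel edges close to it.

\subsection{The construction}
Put $h=2\sqrt3-3$, so that $0.46<h<0.47$, and
\begin{gather*}
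B=\{|x|\leq2,\ |y|\leq2,\ |x|+|y|\leq3\},\qquad\Pi=\{0\}\times[-h,h],\\
u_a=\max\{0,\ a-x,\ x-3a,\ |y|-x\},\qquad\rho=3-x+u_0 .
\end{gather*}
The \emph{model cells} are four parts of $B$: the top cell $y\geq h+|x|$, its mirror image, and the two side cells $\pm x\geq0$, $|y|\leq h+|x|$. Each contains two vertices of $B$.

The \emph{moment vector} in $\R^7$ of an even measure consists of the integrals of $1,x,y$ over the top cell and of $1,x$ over each side cell. It vanishes exactly when the measure kills affine functions on all four cells.

We treat cases (I) and (II) together, with $A$ constant. They give $n=3$ and $n=4$. Parameters are chosen in the order in which they appear.

\smallskip
\emph{Step 1: seven edges.} Consider the barycentres of the model cells for the measure $\rho\,dp$. Choose $\varrho$ so that the balls of radius $3\varrho$ about them lie in the cells. Take $\e$ from Lemma \ref{conc} with $C=2\int_B\rho$.

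Choose seven points, off the corner locus of $u_0$ and within $\e/2$ of the barycentres. Three of them span a triangle with the top barycentre in its interior. For each side cell, two lie above the axis, on opposite sides of the vertical line through its barycentre.

Let $u_*$ be an even sum of functions $\ell_+$, with primitive slopes and distinct rational lines $\{\ell=0\}$. We require that $u_*$ vanish near $\Pi$, and that its corner locus have a very short edge $e_j$ at each of the seven points. Three lines missing $\Pi$ produce one such edge.

Subtract from $\rho\,dp$ a mass $t_j$ at the midpoint of each $e_j$ and at its mirror image. The vanishing of the moment vector is an invertible linear system for $t\in\R^7$. Its solution $t^0$ has positive entries. Fix a compact box of positive vectors centred at $t^0$.

\smallskip
\emph{Step 2: the inner part.} Take a small rational $a>0$, and then a large integer $K\geq5$. Let $u^1$ be a very close unimodular approximation of $Ku_a+u_*$. It has edges close to the $e_j$, which we denote by the same letters. The edge of $u_a$ from $(a,a)$ to $(3a,3a)$ splits into $K$ edges. After subtracting a small constant we have, near $\Pi$ and for $\frac32a\leq x\leq\frac52a$,
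\begin{equation}\label{strip}
u^1=\sum_{i=1}^K(|y|-x-y_i)_+ .
\end{equation}
Here the $y_i$ are distinct rational numbers, as small as we like. Let $\bar y$ be their mean, and put $\Sigma=\sum(y_i-\bar y)^2>0$.

\smallskip
\emph{Step 3: the constants.} We choose rational numbers $c$, $W$ and $\eta>0$, with $W$ large and $\eta$ small, such that
\begin{equation}\label{eta}
W\eta-\tfrac12(\Sigma+\eta^2)=Kc.
\end{equation}
We write $x'=x+\bar y-\eta$.

In case (I), take $c=3/2$ and a small $\eta$, and define $W$ by \eqref{eta}. Put
\[
A=1/(W+3K),\qquad W_0=W+Kx'.
\]

In case (II), take a rational $r<1$ close to $1$. Put
\begin{gather*}
\alpha=\frac1{1-r^2},\qquad\gamma=\alpha r,\qquad x_0=\alpha r^4,\qquad c=\frac{r^2(r^2+2)}2,\\
W_0=W=K(\gamma+x_0),\qquad A=\frac1{K\gamma},\qquad v=W+Kx'.
\end{gather*}
The small root $\eta$ of \eqref{eta} tends to $0$ as $r\to1$. Replace it by a nearby rational number, and restore \eqref{eta} by a small rational change of the $y_i$. This is possible because $\Sigma$ is a semipositive rational quadratic form of rank $K-1\geq4$. By Hasse--Minkowski it represents every positive rational number, and rational points are then dense on the level set. The change only perturbs the constants of some pieces of $u^1$, which stays unimodular.

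\smallskip
\emph{Step 4: the boundary.} Write $B=\{\max_i\ell_i\leq0\}$, where $\ell_i$ has primitive slope $n_i$. Take a small rational $\delta_0>0$ and a large integer $K'$. Apply Lemma \ref{refine} to
\[
\max\{u^1,\ W_0-\delta_0+K'\max_i\ell_i\}.
\]
We get a unimodular $u$ which equals $u^1$ on $B$ outside an arbitrarily thin collar. The function $w=W_0-u$ is positive on $B$, and at most $\delta_0$ on $\partial B$.

The corner locus meets $\partial B$ only near the vertices of $B$. There it consists of parallel edges, with slope jumps $n_i-n_{i+1}$. After a small perturbation, none passes through a vertex of $B$. Since $n_i-n_{i+1}$ forms a lattice basis with each of $n_i$ and $n_{i+1}$, the polytope $\{|z_1|\leq w\}$ is Delzant.

\smallskip
\emph{Step 5: the sinks.} Let $e$ be an edge of $u^1$ in the interior of $B$, of lattice length $|e|$, between pieces $\ell$ and $\ell'$. Replacing $u$ by $\max\{u,\frac12(\ell+\ell'+\eta')\}$ blows up two edges of the polytope. It stays Delzant if $\eta'$ is below a bound depending only on $u^1$. The new piece has $\beta=1/2$. Its domain lies in $\{|\ell-\ell'|\leq\eta'\}$ and has area $2\eta'|e|+O(\eta'^2)$. We call it a \emph{sink of width $\eta'$}.

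Make a sink of width $\eta$, the \emph{long sink}, along the edge $y=x+y_1$ of \eqref{strip}. Make a sink of width $Kt_j/(W|e_j|)$ along each $e_j$, with $t$ in the box of Step 1. Do the same for the mirror images. From now on $u$ and $w=W_0-u$ denote the modified functions.

\smallskip
Normalize $\mu$ by dividing it by $AK$ in case (I) and by $K$ in case (II). Its density becomes $\hat\rho+(\beta-1)\hat v$, where $\hat\rho$ and $\hat v$ are the normalizations of $v-Rw$ and $v$. Explicitly,
\begin{align*}
\text{(I)}\quad&\hat\rho=3-x'+u/K,&&\hat v=W/K+3,\\
\text{(II)}\quad&\hat\rho=r(1+r^2+r^4)-r^3x'+(r^3+x'/\gamma)\,u/K,&&\hat v=W/K+x'.
\end{align*}
Thus $\hat\rho\geq2$ on $B$, and $\hat\rho$ is uniformly close to $\rho$ outside the collar. Near $\Pi$ we have $|\partial_x\hat\rho|\leq3$. The measure is negative exactly on the sinks. The sink along $e_j$ has mass close to $-t_j$, and the long sinks have mass $O(a)$. Step 4 makes the mass of the collar and of $\partial B$ as small as we like.

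Condition \eqref{fibre} holds. Indeed $\beta\geq1/2$ and $v>Rw$. This gives $2\kappa_1>A$ in case (I), and $2\kappa_1+\kappa_2>A$ in case (II). In case (II) we also have $\kappa_1+2\kappa_2\geq(\frac52-o(1))/W>A$, since $AW=1+r^3<2$.

\subsection{The crease}
Let $\Phi(x,y)$ be the integral of the density over $\{x\}\times[0,y]$, and put $Y=y-\eta$. For $\frac32a\leq x\leq\frac52a$ and $y$ near $h$, formula \eqref{strip} gives
\[
\int_0^y\beta=Y,\qquad\int_0^yu=\tfrac K2(Y-x')^2+\tfrac12(\Sigma+\eta^2).
\]
Put $\tau=x_0+x'$ in case (II). Using \eqref{eta} we find
\begin{align*}
\text{(I)}\qquad\ \ \Phi&=\tfrac12Y^2+(3-2x')Y+\tfrac12x'^2-\eta x'-\tfrac32,\\
\text{(II)}\qquad\gamma\Phi&=\tfrac\tau2Y^2+(\gamma^2-\tau^2)Y+\tfrac\tau2(x'^2-2c).
\end{align*}
As $W\to\infty$, $\Phi$ tends in both cases to $\frac12Y^2+(3-2x')Y+\frac12x'^2-\frac32$, whose larger root is $h+(2-\sqrt3)x'$. So $\Phi=0$ defines a curve $y=\phi(x)$, with $\phi$ close to $h$ and $|\phi'|<1$. It does not depend on $t$.

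\emph{The function $\phi$ is strictly convex.} In case (I),
\[
\phi-\eta=2x'-3+\sqrt{3(2-x')^2+2\eta x'},
\]
and the quadratic under the root has no real zero.

In case (II) put $\xi=\tau/\alpha<1$ and $\zeta=\sqrt{1+2\xi}$. The constants were chosen so that the discriminant is
\begin{equation}\label{disc}
D=(\gamma^2-\tau^2)^2-\tau^2(x'^2-2c)=\gamma^4(1-3\xi^2+2\xi^3)=\gamma^4(1-\xi)^2\zeta^2.
\end{equation}
Therefore
\[
\phi-\eta=\tau+\alpha r^2\Big(\frac2{1+\zeta}-\zeta\Big).
\]
The bracket is convex and decreasing in $\zeta$, and $\zeta$ is strictly concave in $x$. This proves the claim.

Choose an interval $I\subset[\frac32a,\frac52a]$ with distinct rational endpoints. In case (II) choose them so that $\zeta$ is rational there too. Let $\psi$ be the convex function which equals $\phi$ on $I$, and has slope $-1$ to the left of $I$ and $+1$ to the right. Put
\[
g=\max\{|y|,\psi(x)\}.
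\]
The polygon $B$ is divided into four convex \emph{cells} and the region $G=\{x\in I,\ |y|\leq\phi(x)\}$. The cells are $\{\pm y\geq\psi(x)\}$ and the two parts of $\{|y|\leq\psi(x)\}$ on either side of $G$. They are close to the model cells, and $g$ is affine on each. From now on moment vectors refer to these cells.

\begin{lem}\label{rat}
In case (II), the moment vector of $\mu$ is rational if $t$ is.
\end{lem}

\begin{proof}
The measure is piecewise polynomial over $\Q$ on rational polygons, and the side cells are rational polygons. So it suffices to integrate $1,x,y$ over the upper half of $G$. The first two integrals vanish, since $\Phi(x,\phi(x))=0$. The third is $-\int_I\int_0^{\phi}\Phi\,dy\,dx$.

Put $b=\gamma^2-\tau^2$. The polynomial (II) is $\big((\tau Y+b)^2-D\big)/(2\tau)$. So the third integral differs by a rational number from
\[
-\frac1\gamma\int_I\frac{3Db-b^3-2D^{3/2}}{6\tau^2}\,d\tau .
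\]
By \eqref{disc}, the integrand is a rational differential in $\zeta$, defined over $\Q$. Its only finite poles are $\zeta=\pm1$, where $\tau$ is a local coordinate vanishing at the pole. At $\tau=0$ we have $D\neq0$ and $D'=b'=0$, so both residues vanish. Hence it has a primitive in $\Q(\zeta)$.
\end{proof}

\subsection{Proof of Theorem B}
\emph{The moments.} The moment vector of $\mu$ is a continuous function of $t$. It is uniformly as close as we like to the invertible affine function of Step 1. By Brouwer's theorem it takes every sufficiently small value at some interior point of the box. In case (I) we choose $t$ so that it vanishes.

In case (II) we want $t$ to be rational. At a vertex $p_0$ of $B$, let $\xi_1,\xi_2\geq0$ be the lattice coordinates. For a finite set $\cE$ of very small positive rationals, we may add $\sum_{e\in\cE}(e-\xi_1-\xi_2)_+$ to $u$, and likewise at the mirror vertex. This is a sequence of blow-ups of vertices of $\{|z_1|\leq w\}$. It preserves the Delzant condition, \eqref{fibre}, and the positivity of $\mu$ near $p_0$.

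Up to normalization, each $e$ changes the integral of an affine function $\ell$ near $p_0$ by
\[
\int_B(e-\xi_1-\xi_2)_+R\ell\,dp-\int_{\partial B}(e-\xi_1-\xi_2)_+v\ell\,d\sigma_B .
\]
This is a polynomial in $e$ of degree at most $5$. Its coefficient of $e^2$ is $-v(p_0)\ell(p_0)$. If $\ell(p_0)=0$, its coefficient of $e^3$ is $-\frac16v(p_0)(\partial_{\xi_1}+\partial_{\xi_2})\ell$.

The direction $\partial_{\xi_1}+\partial_{\xi_2}$ is vertical at $(\pm1,2)$ and horizontal at $(\pm2,1)$. So an affine $\ell$ whose polynomials vanish at both $(\pm1,2)$ is zero. The same holds for an even affine $\ell$ whose polynomial vanishes at $(2,1)$, or at $(-2,1)$. Hence the four vertices give polynomial maps to $\R^7$ whose images span.

Take $U_\delta$ from Lemma \ref{arith} with $\delta$ very small, and choose $t$ with moment vector in $-U_\delta$. This is an open condition, so we may take $t$ rational. By Lemmas \ref{rat} and \ref{arith}, suitable sets $\cE$ at the vertices make the moment vector zero. The polytope $P$ is then rational.

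\smallskip
\emph{Semistability.} Let $x$ lie in the projection of the long sink. Let $\mu_x=\mu_x^+-\mu_x^-$ be the measure given by the density on the segment $I_x=\{x\}\times[-\psi(x),\psi(x)]$. Its total mass is zero for $x\in I$.

We claim that the mass is positive for $x\notin I$. The long sink contributes at least $-\eta\hat v$ to $\Phi(x,\psi(x))$, with equality over $I$. Also $\hat\rho\geq2$, $|\partial_x\hat\rho|\leq3$ and $\psi<0.6$. So, moving away from $I$, the function $\int_0^{\psi}\hat\rho\,dy-\eta\hat v$ increases at a rate of at least $2-1.8-\eta>0$. This proves the claim.

Hence there is $\theta(x)\in[0,1]$, equal to $1$ exactly on $I$, such that
\[
\nu_x=\theta(x)\mu_x^+-\mu_x^-
\]
has mass zero. Being even, $\nu_x$ kills affine functions. Its negative part lies in $|y|\leq4a$. Since $a$ is small, Lemma \ref{conc} applies to $\nu_x/\theta(x)$ whenever $\theta(x)>0$. So $\nu_x$ is semistable, and for $x\in I$ its null functions are affine on $I_x$.

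The remainder $\mu-\int\nu_x\,dx$ vanishes on $G$ and kills affine functions on each cell. Its negative part consists of the sinks along the $e_j$ and their mirror images. By Step 1, Lemma \ref{conc} applies on each cell. The support of the positive part has the whole cell as its convex hull. We conclude that $\mu$ is semistable. Its null functions are exactly the convex functions which are affine on each cell and on each $I_x$ with $x\in I$.

\smallskip
\emph{The null functions.} The function $g$ is one of them, and it is not piecewise-linear because $\phi$ is strictly convex. Let $f$ be another. On $G$ we have $f_{yy}=0$, hence $f_{xy}=0$ by convexity. After subtracting an affine function, we may assume that $f$ is independent of $y$ on $G$, and that $f=cy$ on the top cell. Then $f=c\phi(x)=cg$ on $G$.

On the bottom cell, and then on each side cell, $f$ and $cg$ are affine and agree on a subset of the boundary not contained in a line. So $f=cg$ everywhere, and $c\geq0$.

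Lemmas \ref{box} and \ref{null} now give the first part of Theorem B, with a lattice polytope in case (II). The last assertion follows from Proposition \ref{real}. \qed

\section{Remarks about the range of the results}

Together with \cite{Don09}, Theorem A shows that uniformity can be dropped from the toric coercivity theorem of \cite{His16} exactly when $n\leq2$. The bound in Theorem C is also optimal, since the only toric curve is $\mathbb P^1$.

One case of Theorem B is left open. We do not know whether a three-dimensional \emph{lattice} polytope can have the stated property. In case (I) the integral corresponding to that of Lemma \ref{rat} contains a logarithm, and the fourth dimension serves to remove it.

Finally, the polytopes are obtained by successive choices of parameters and have many facets. We have not tried to write one down numerically or to minimize the Picard number.

\end{document}
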